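\documentclass[10pt]{article}
\usepackage[english]{babel}
\usepackage{a4}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\Fi}{\mathbf F}
\newcommand{\Ql}{\Q_\ell}
\newcommand{\Zl}{\Z_\ell}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Mct}{\mathcal M^{\mathrm{ct}}}
\newcommand{\A}{\mathcal A}
\newcommand{\Adec}{\mathcal A^{\mathrm{dec}}}
\newcommand{\VV}{\mathbb V}
\newcommand{\WW}{\mathbb W}
\newcommand{\eps}{\epsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
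\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Max}{Max}
\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}

\title{Equidistribution of Frobenius eigenvalues\\ in the cohomology of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every genus $g\geq3$ we determine the asymptotic size of the inner cohomology of $\M_g$ with symplectic coefficients of large weight, and the limit distribution of its Frobenius eigenvalues. The Fourier coefficients of the limit are given by counts of maximal and minimal curves. It follows that, in every characteristic, the supersingular locus has at most half the dimension of $\M_g$.

\tableofcontents
\end{abstract}

\section{Introduction and results}

In this paper we prove an equidistribution law for Frobenius eigenvalues in the middle cohomology of the moduli spaces $\Mb_{g,n}$, for arbitrary genus $g$ and large $n$.

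Bergstr\"om and Tommasi \cite{BT} assembled the cohomology of $\Mb_4$ from the strata given by dual graphs, using equivariant point counts that are polynomials in $q$. Polynomial counts are now known to be exceptional \cite{CLPW}. The Galois representations that occur beyond them have been identified in small weight, or for small $g$ and $n$; see \cite{BF}, \cite{BCPS}, \cite{BIKL} and the surveys \cite{Larson}, \cite{Payne}. We are concerned with the opposite range.

Put $d=3g-3$. A partition $\lambda=(\lambda_1\geq\dots\geq\lambda_g\geq0)$ defines an irreducible representation $V_\lambda$ of $\Sp_{2g}$ and an $\ell$-adic local system $\VV_\lambda$ of weight $\abs\lambda$ on $\M_g$. The \emph{inner cohomology} $H^k_!(\M_g,\VV_\lambda)$ is the image of $H^k_c$ in $H^k$. It is a subquotient of $H^{k+n}(\Mb_{g,n})$ for $n=\abs\lambda$. We write
$$S_\lambda:=H^d_!(\M_g,\VV_\lambda).$$
This Galois representation is unramified outside $\ell$ and pure of weight $d+\abs\lambda$.

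In genus one the inner cohomology comes from elliptic cusp forms. In genus two, and in genus three for even $\abs\lambda$, it is governed by Siegel modular forms (\cite{Petersen}, \cite{BFG}). For modular forms the trace formula for Hecke operators gives both the growth of the dimension with the weight and the limit distribution of the eigenvalues at a fixed prime. The latter is the vertical Sato--Tate law (\cite{Serre}, \cite{CDF}, \cite{ST}). For $g\geq4$, and for $g=3$ with $\abs\lambda$ odd, no Hecke operators on $S_\lambda$ are known. We show that both results nevertheless have analogues.

Recall that $\dim V_\lambda$ is a polynomial in $\lambda$ of degree $g^2$, and that the orbifold Euler characteristic of $\M_g$ is $\chi(\M_g)=B_{2g}/(4g(g-1))$ by \cite{HZ}. The \emph{sign} of $\lambda$ is $\eps=(-1)^{\abs\lambda}$.

\begin{theorem}\label{size}
For every $g\geq3$ there are positive rational numbers $c_g^+$ and $c_g^-$ such that, for $\lambda\neq0$ of sign $\eps$,
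$$\dim S_\lambda=c_g^\eps\dim V_\lambda+O(\abs\lambda^{g^2-1}).$$
For $k\neq d$ the dimension of $H^k_!(\M_g,\VV_\lambda)$ is $O(\abs\lambda^{g^2-1})$. As $g\to\infty$, we have $c_g^\pm=\abs{\chi(\M_g)}\,(1+O(1/g))$.
\end{theorem}

Let $q$ be a square. A smooth curve over $\Fi_q$ is \emph{minimal}, respectively \emph{maximal}, if Frobenius acts on its first cohomology as $\sqrt q$, respectively $-\sqrt q$. Let $\Min_g(q)$ and $\Max_g(q)$ be the numbers of such curves of genus $g$, each isomorphism class being counted with weight $1/\abs{\Aut_{\Fi_q}(C)}$. Our main result is the following.

\begin{theorem}\label{main}
Fix $g\geq3$, a prime $p\neq\ell$ and a sign $\eps$. There is a probability measure $\mu^\eps_{g,p}$ on the unit circle with the following properties.
\begin{itemize}
\item[(i)] Let $\lambda$ run through any sequence of partitions of sign $\eps$ such that $\dim V_\lambda/\abs\lambda^{g^2-1}\to\infty$. Then the eigenvalues of $F_p$ on $S_\lambda$, divided by $p^{(d+\abs\lambda)/2}$, become equidistributed with respect to $\mu^\eps_{g,p}$.
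\item[(ii)] The odd Fourier coefficients of $\mu^\eps_{g,p}$ vanish. For even $r>0$ and $q=p^r$,
\begin{equation}\label{moments}
\int z^r\,d\mu^\eps_{g,p}=\frac{(-1)^d}{c_g^\eps\,q^{d/2}}\Bigl(\Min_g(q)+\eps\Max_g(q)+R^\eps_g(q)\Bigr).
\end{equation}
Here $R^\eps_g(q)$ is the contribution of the reducible curves, defined in \eqref{defR}. It satisfies $\abs{R^\eps_g(q)}\leq Cg^{-1}c_g^\eps\,q^{(d-1)/2}$ for an absolute constant $C$.
\end{itemize}
\end{theorem}

The condition in (i) holds, for instance, if $\lambda\to\infty$ inside a closed cone that meets the walls of the Weyl chamber only at the origin.

Formula~\eqref{moments} can be read in both directions. The Fourier coefficients of a probability measure are bounded by~$1$, and this restricts the curves.

\begin{theorem}\label{ss}
For every $g\geq3$ and every prime $p$, the supersingular locus of $\M_g\otimes\Fi_p$ has dimension at most $(3g-3)/2$. Moreover, for every square prime power $q$,
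$$\Min_g(q)+\Max_g(q)\leq(1+C/g)\,c_g^+\,q^{(3g-3)/2}.$$
\end{theorem}

The published bounds that we know for this dimension, valid for all $g$ and $p$, are of size $2g$. They come from the locus of $p$-rank zero, which has dimension $2g-3$ (\cite{FG}, \cite{AP}). In the other direction, information on curves gives information on the measure.

\begin{corollary}\label{haar}
For fixed $p$, the measures $\mu^\pm_{g,p}$ converge to the uniform measure on the circle as $g\to\infty$. If $g$ is even, then $\mu^\pm_{g,p}$ has a real analytic density.
\end{corollary}

The results on $S_\lambda$ are asymptotic in $\lambda$. They do not determine the cohomology of any individual $\Mb_{g,n}$, and they say nothing about constant coefficients.

The main step is to show that the cohomology of a perverse sheaf of geometric origin on $\A_g$, twisted by $\VV_\lambda$, lies in a single degree up to an error $O(\abs\lambda^{g^2-1})$. After that, counting points takes the place of the trace formula for Hecke operators. We obtain the concentration from the vanishing of cohomology at infinite $\ell$-power level, which is due to Scholze \cite{Scholze} and was applied to moduli of curves by Reinecke \cite{Reinecke}.

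Deducing bounds from completed cohomology is a method of Calegari and Emerton \cite{CE}. Our passage from infinite level to large weight follows the strategy of Fu \cite{Fu} for $\mathrm{SL}_2$ and rests on a theorem of Ardakov and Wadsley \cite{AW}. The corresponding approximation problem for general groups is posed in \cite{GJ}. The role of points with scalar Frobenius goes back to Ihara's work on towers of curves \cite{Ihara}.

The paper is organized as follows. In Section~\ref{strat} we state the concentration theorem, apply it to the Torelli map and prove Theorem~\ref{size}. In Section~\ref{count} we count points and prove the other results above. The last two sections supply the inputs of Section~\ref{strat}. In Section~\ref{hodge} we show by a Hodge Euler characteristic that $c_g^\pm\neq0$, and in Section~\ref{iwasawa} we prove the concentration theorem.

\subsection*{Notation}
We fix an odd prime $\ell$ and an isomorphism $\overline\Q_\ell\cong\C$. Cohomology is taken over an algebraically closed field, which is $\C$ unless another is indicated. The geometric Frobenius of $\Fi_q$ is $F_q$.

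Let $\A_g$ be the stack of principally polarized abelian varieties, with $\A_0$ a point. Let $i:\Adec_g\to\A_g$ be the closed locus of products and $j$ the inclusion of its complement. The local system $\VV$ on $\A_g$ is the first cohomology of the universal family, and $\VV_\lambda\subset\VV^{\otimes\abs\lambda}$. We denote by $A$ the quotient of Siegel space by the principal congruence subgroup of level $\ell^2$. It is a smooth variety and a finite Galois cover of $\A_g$. Sheaves on $\A_g$ are treated as equivariant sheaves on a level cover, and we use the theory of perverse sheaves of \cite{BBD}.

For a constructible complex $P$ on $\A_g$, let $\chi(P)$ be its orbifold Euler characteristic. It is the Euler characteristic of $H^\bullet_c(A,P)$ divided by the degree of $A\to\A_g$. The automorphism $-1$ splits $P$ into eigenspaces $P^+\oplus P^-$.

A family of numbers indexed by $\lambda$ is \emph{negligible} if it is $O((1+\abs\lambda)^{g^2-1})$. A family of vector spaces is negligible if its dimensions are. Let $\theta\neq\pm1$ be a fixed element of the compact symplectic group. Its centralizer has fewer than $g^2$ positive roots, so by Weyl's character formula
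\begin{equation}\label{weyl}
\Tr(\theta,V_\lambda)\ \text{ is negligible.}
\end{equation}

\section{The stratification of the Torelli locus}\label{strat}

\subsection{Perverse sheaves on $\A_g$}
In this subsection $g\geq1$ is arbitrary.

\begin{definition}
A constructible $\Ql$-complex on $A$ is \emph{geometric} if every simple constituent of its perverse cohomology sheaves is, up to shift, a summand of $Rf_*\Ql$ for some projective morphism $f:Y\to A$ with $Y$ smooth. A complex on $\A_g$ is geometric if its pull-back to $A$ is.
\end{definition}

Geometric complexes are stable under cones, summands, perverse cohomology and perverse subquotients. By the decomposition theorem, $Rf_*\Ql$ is geometric for $f$ as in the definition. By resolution of singularities and induction on the dimension, so is $Rf_!\Ql$ for any morphism $f$ from a variety to $A$.

The following theorem is proved in Section~\ref{iwasawa}.

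\begin{theorem}\label{conc}
Let $P$ be a constructible $\Ql$-complex on $A$.
\begin{itemize}
\item[(i)] If $P\in{}^pD^{\leq0}$, then $H^k_c(A,P\otimes\VV_\lambda)$ is negligible for $k>0$.
\item[(ii)] If $P$ is geometric, then for every $k$ the map $H^k_c(A,P\otimes\VV_\lambda)\to H^k(A,P\otimes\VV_\lambda)$ has negligible kernel and cokernel.
\end{itemize}
\end{theorem}

Taking invariants under the covering group gives the same statements on $\A_g$.

\begin{corollary}\label{perv}
Let $P$ be a geometric perverse sheaf on $\A_g$. For $k\neq0$, the groups $H^k_c(A,P\otimes\VV_\lambda)$ and $H^k_c(\A_g,P\otimes\VV_\lambda)$ are negligible. For $\lambda$ of sign $\eps$, the difference
$$\dim H^0_c(\A_g,P\otimes\VV_\lambda)-2\chi(P^\eps)\dim V_\lambda$$
is negligible. In particular $\chi(P^\pm)\geq0$.
\end{corollary}

\begin{proof}
The case $k>0$ is Theorem~\ref{conc}(i). For $k<0$, apply (i) to the Verdier dual of $P$ and then use (ii).

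It remains to compute the Euler characteristic. Stratify the coarse space of $\A_g$ so that the automorphism groups $G_x$ and their actions on the stalks of $P$ and $\VV$ are constant along each stratum. Choose a point $x$ in each stratum $S$. The Euler characteristic of $H^\bullet_c(\A_g,P\otimes\VV_\lambda)$ is
$$\sum_S\frac{\chi_c(S)}{\abs{G_x}}\sum_{\gamma\in G_x}\Tr(\gamma,P_x)\Tr(\gamma,V_\lambda).$$
The terms with $\gamma=\pm1$ add up to $2\chi(P^\eps)\dim V_\lambda$. The others are negligible by \eqref{weyl}.
\end{proof}

The non-negativity of Euler characteristics of perverse sheaves on $\A_g$ was proved in another way by Arapura and Patel \cite{ArP}.

\subsection{The Torelli map}\label{torelli}
Let $g\geq2$ and let $\Mct_g$ be the stack of stable curves of compact type. The Torelli map $t:\Mct_g\to\A_g$ is representable and projective. The preimage of $\A_g\setminus\Adec_g$ is $\M_g$, and $t$ is finite over this open set. Put
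$$K:=j_{!*}\,j^*Rt_*\Ql[d],\qquad c_g^\pm:=2\chi(K^\pm).$$
The perverse sheaf $K$ is self-dual. By the decomposition theorem it is a summand of $Rt_*\Ql[d]$, so it is geometric. We also have $i^*K\in{}^pD^{\leq-1}$.

\begin{proposition}\label{inner}
The representation $S_\lambda$ is a subquotient of $H^0_c(\A_g,K\otimes\VV_\lambda)$, and the difference of their dimensions is negligible. For $k\neq d$, the group $H^k_!(\M_g,\VV_\lambda)$ is negligible.
\end{proposition}

\begin{proof}
The map that defines inner cohomology factors as
\begin{multline*}
H^{k}_c(\M_g,\VV_\lambda)\xrightarrow{\ a\ }H^{k-d}_c(\A_g,K\otimes\VV_\lambda)\\
\xrightarrow{\ b\ }H^{k-d}(\A_g,K\otimes\VV_\lambda)\xrightarrow{\ a'\ }H^{k}(\M_g,\VV_\lambda).
\end{multline*}
For $k\neq d$ the second group is negligible by Corollary~\ref{perv}. Let $k=d$. The cokernel of $a$ embeds in $H^0_c(\Adec_g,i^*K\otimes\VV_\lambda)$, which is negligible by Theorem~\ref{conc}(i). The kernel of $a'$ is dual to the cokernel of $a$. The kernel of $b$ is negligible by Theorem~\ref{conc}(ii).
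\end{proof}

\subsection{The sum over trees}
For a geometric complex $P$ on $\A_h$ put $\norm P:=\sum_k\chi({}^pH^kP)$. For $h=0$ this is the total dimension. The function $\chi$ is additive, and it is non-negative on geometric perverse sheaves. Hence $\norm\cdot$ is subadditive in distinguished triangles, does not increase on passing to a summand, and bounds $\abs{\chi(P)}$. Corollary~\ref{perv} gives
\begin{equation}\label{total}
\sum_k\dim H^k_c(\A_g,P\otimes\VV_\lambda)\leq2\norm P\dim V_\lambda+\text{negligible}.
\end{equation}

Let $\beta_{h,n}$ be the norm of $Rf_!\Ql$ for the map $f:\M_{h,n}\to\A_h$. The \emph{weight} of a stable tree is the product of the numbers $\beta_{g_v,n_v}$ over its vertices. Let $T_g$ be the sum of the weights of the stable trees of genus $g$ that have no legs and at least one edge.

\begin{proposition}\label{trees}
We have $\norm{i_*i^*K}\leq T_g$, and $T_g=O(\abs{\chi(\M_g)}/g)$.
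\end{proposition}

\begin{proof}
The complex $i_*i^*K[-d]$ is a summand of the direct image of the constant sheaf on $\Mct_g\setminus\M_g$. Stratify this space by dual graphs. The direct image from a stratum is a summand of the direct image from $\prod_v\M_{g_v,n_v}$. The product map $\prod_v\A_{g_v}\to\A_g$ is finite and representable, so it preserves perversity and $\chi$. Therefore the norm of the contribution of a stratum is at most the weight of its tree. This proves the first claim.

Put $x_g=\abs{\chi(\M_g)}$. The triangle $j_!j^*K\to K\to i_*i^*K$ gives first $\norm K=\chi(K)\leq x_g+T_g$, and then
$$\beta_{g,0}\leq x_g+2T_g.$$
For the forgetful map $\pi:\M_{h,n+1}\to\M_{h,n}$, the complex $R\pi_!\Ql$ is built from shifts of $\VV$ and of $n+2$ constant sheaves. Hence $\beta_{h,n+1}\leq(2h+n+2)\beta_{h,n}$.

Let $u_g$ be the sum of the weights of the stable trees of genus $g$ with one leg. For $g\geq2$, such a tree arises from a stable tree without legs by attaching the leg to a vertex or to the middle of an edge. The latter tree has at most $2g-2$ vertices and $2g-3$ edges, so attaching the leg in all possible ways multiplies its weight by at most $12g$. Cutting an edge gives a bound in the other direction. Thus
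\begin{equation}\label{rec}
u_g\leq12g\,(x_g+3T_g),\qquad T_g\leq\sum_{1\leq h\leq g/2}u_hu_{g-h}.
\end{equation}

By the asymptotics of the Bernoulli numbers, $\pi^{2g}x_g/(g!)^2$ lies between two positive multiples of $g^{-5/2}$. So the numbers $v_g=\pi^{2g}u_g/(g!)^2$ satisfy
\begin{equation}\label{recv}
v_g\leq C_1g^{-3/2}+C_1g\sum_{1\leq h\leq g/2}\binom gh^{-2}v_hv_{g-h}
\end{equation}
for some constant $C_1$. From $\binom gh\geq(g/h)^h$ we get
\begin{equation}\label{binom}
\sum_{1\leq h\leq g/2}2^h\binom gh^{-2}=O(g^{-2}).
\end{equation}
Induction on $g$ now shows that $v_g\leq\delta\rho^g$, if $\delta$ is chosen small and then $\rho$ large.

Suppose that $v_g=O(\rho^g)$ for some $\rho\geq1$. Put $\rho'=\max(1,\rho/2)$ and $w_g=g^{3/2}v_g/\rho'^{\,g}$. By \eqref{recv} and \eqref{binom} we have $w_g\leq C_1+O(1/g)\max_{h<g}w_h$, so $w_g$ is bounded. After finitely many repetitions of this step we reach $v_g=O(g^{-3/2})$. The second inequality in \eqref{rec}, together with \eqref{binom}, now gives $\pi^{2g}T_g/(g!)^2=O(g^{-7/2})$.
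\end{proof}

\begin{proof}[Proof of Theorem~\ref{size}]
The estimates in $\lambda$ follow from Proposition~\ref{inner} and Corollary~\ref{perv}. The numbers $c_g^\pm$ are positive by Proposition~\ref{positive} below.

At the Jacobian of a smooth non-hyperelliptic curve, the stalks of $K^+$ and $K^-$ both have dimension one. At a point of the hyperelliptic locus $\mathcal H_g$ they have dimensions one and zero. Hence
$$c_g^\eps=(-1)^d\bigl(\chi(\M_g)+\eps\chi(\mathcal H_g)\bigr)+2\chi(i_*i^*K^\eps).$$
Here $(-1)^d\chi(\M_g)$ is positive, and $\abs{\chi(\mathcal H_g)}=(2g-1)!/(2\,(2g+2)!)<1$. The last term is $O(\abs{\chi(\M_g)}/g)$ by Proposition~\ref{trees}.
\end{proof}

\section{Counting points over finite fields}\label{count}
In this section $g\geq3$, and $q=p^r$ is a power of a prime $p\neq\ell$.

\subsection{Reduction modulo $p$}
The sheaf $K$ is a summand of $Rt_*\Ql[d]$ already over $\Q_p$. Indeed, the splitting into perverse cohomology sheaves follows from the relative hard Lefschetz theorem \cite{Deligne68}, and the further splitting by supports is canonical.

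Over $\Z_p$ the stack $\Mct_g$ is smooth and $t$ is proper. So the nearby cycles of $Rt_*\Ql[d]$ are the complex $Rt_*\Ql[d]$ of the special fibre, with trivial action of inertia. The nearby cycles $\overline K$ of $K$ are a Frobenius-stable summand of this complex. They coincide with it outside $\Adec_g$.

Both $\M_g$ and $\Mct_g$ are complements of relative normal crossing divisors in the smooth and proper stack $\Mb_g$, and $\VV_\lambda$ is tamely ramified along these divisors. Their compactly supported cohomology with coefficients in $\VV_\lambda$ is therefore the same on the two fibres. The comparison map is functorial in the complex on $\A_g$, so we may pass to a summand:
\begin{equation}\label{special}
H^k_c(\A_g\otimes\overline\Fi_p,\overline K\otimes\VV_\lambda)\cong H^k_c(\A_g\otimes\overline\Q_p,K\otimes\VV_\lambda).
\end{equation}
By the five lemma, \eqref{special} also holds with $\Adec_g$ in place of $\A_g$. In both cases the left hand side is a summand of a group $H_c^{d+k}(-,\VV_\lambda)$, and so has weights at most $d+k+\abs\lambda$ by \cite{WeilII}.

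For $X\in\A_g(\Fi_q)$, let $\tau(X)$ be the trace of $F_q$ on the stalk of $\overline K[-d]$ at $X$. Let $\theta_X$ be the conjugacy class in the compact symplectic group given by the action of $q^{-1/2}F_q$ on $H^1(X)$. We define
\begin{equation}\label{defR}
R^\eps_g(q):=\sum_{\theta_X=1}\frac{\tau(X)}{\abs{\Aut_{\Fi_q}(X)}}+\eps\sum_{\theta_X=-1}\frac{\tau(X)}{\abs{\Aut_{\Fi_q}(X)}},
\end{equation}
where $X$ runs over the isomorphism classes in $\Adec_g(\Fi_q)$.

\subsection{The limit measure}

\begin{proof}[Proof of Theorem~\ref{main}]
The Lefschetz trace formula \cite{Behrend} and \eqref{special} give
\begin{multline}\label{lef}
q^{-\abs\lambda/2}\sum_k(-1)^k\Tr\bigl(F_q,H^k_c(\A_g,K\otimes\VV_\lambda)\bigr)\\
=(-1)^d\sum_{X}\frac{\tau(X)}{\abs{\Aut_{\Fi_q}(X)}}\Tr(\theta_X,V_\lambda).
\end{multline}
The sum is over the finitely many isomorphism classes in $\A_g(\Fi_q)$. Fix $q$ and let $\lambda$ vary with sign $\eps$.

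All eigenvalues of $q^{-\abs\lambda/2}F_q$ on the left are bounded by $q^d$. By Corollary~\ref{perv} and Proposition~\ref{inner}, the left hand side therefore differs from $q^{-\abs\lambda/2}\Tr(F_q,S_\lambda)$ by a negligible amount.

On the right, the terms with $\theta_X\neq\pm1$ are negligible by \eqref{weyl}. If $r$ is odd there are no other terms, because the trace of $F_q$ on $H^1(X)$ is an integer. Let $r$ be even. Outside $\Adec_g$ we have $\overline K[-d]=t_*\Ql$, so this part of the sum is a sum over smooth curves with weights $1/\abs{\Aut_{\Fi_q}(C)}$. We find that
$$\frac{\Tr(F_q,S_\lambda)}{q^{\abs\lambda/2}}-(-1)^d\bigl(\Min_g(q)+\eps\Max_g(q)+R^\eps_g(q)\bigr)\dim V_\lambda$$
is negligible. Divide by $q^{d/2}\dim S_\lambda$ and use Theorem~\ref{size}. Along any sequence as in (i), the $r$-th moment of the normalized eigenvalues converges to the value stated in (ii), for every $r>0$. Since these eigenvalues lie on the unit circle, the limit measure exists by Weyl's criterion.

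It remains to bound $R_g^\eps(q)$. Apply \eqref{lef} to $\Adec_g$. Up to a negligible amount, its right hand side is $(-1)^dR^\eps_g(q)\dim V_\lambda$. On the left, the groups with $k\geq0$ are negligible, since $i^*K\in{}^pD^{\leq-1}$. The groups with $k<0$ have weights at most $d-1+\abs\lambda$. By \eqref{total} and Proposition~\ref{trees},
$$\abs{R^\eps_g(q)}\leq2T_g\,q^{(d-1)/2}.$$
The numbers $T_g$ and $c_g^\eps$ can be computed with rational coefficients in the complex topology, so they do not depend on $\ell$. By Theorem~\ref{size} and Proposition~\ref{trees}, the ratio $gT_g/c_g^\eps$ is bounded for $g\geq3$.
\end{proof}

\begin{remark}
The same computation for $\M_{1,1}$ has $d=1$, $c^+=1/6$ and no reducible curves. Deuring's mass formula gives $\Min(q)=\Max(q)=(p-1)/24$. For $q=p^{2s}$, the right hand side of \eqref{moments} becomes $(1-p)/(2p^{s})$. These are the Fourier coefficients of the measure found in \cite{Serre} and \cite{CDF}.
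\end{remark}

\subsection{Supersingular curves}

\begin{proof}[Proof of Theorem~\ref{ss}]
Given $p$, choose the odd prime $\ell$ different from $p$. The left hand side of \eqref{moments} has absolute value at most one. With $\eps=+1$ this gives the stated inequality.

Suppose that the supersingular locus has a component of dimension $m$. Let $Z$ be an $m$-dimensional component of its preimage in the moduli scheme of curves with full level $\ell$ structure. It is defined and geometrically irreducible over some field $\Fi_{q_0}$. Let $q$ run through the even powers of $q_0$ with $\sqrt q\equiv1\pmod\ell$.

Take a point of $Z(\Fi_q)$, with curve $C$. The automorphism $q^{-1/2}F_q$ of $H^1(C,\Zl)$ is semisimple. Its eigenvalues are roots of unity, since $C$ is supersingular, so it has finite order. It is also congruent to the identity modulo $\ell$. As $\ell\geq3$, it is the identity, and $C$ is minimal. Therefore
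$$\Min_g(q)\geq\frac{\abs{Z(\Fi_q)}}{\abs{\mathrm{GL}_{2g}(\Fi_\ell)}}.$$
By the Lang--Weil estimate, $\abs{Z(\Fi_q)}\sim q^m$. Since $\Min_g(q)=O(q^{d/2})$, we get $m\leq d/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{haar}]
A minimal or maximal curve over $\Fi_q$ has $q^2+1-2gq$ points over $\Fi_{q^2}$, so there is none when $g\geq q$. By Theorem~\ref{main}(ii), every non-constant Fourier coefficient of $\mu^\pm_{g,p}$ is then $O(1/g)$ as $g\to\infty$.

If $g$ is even, then $d$ is odd, and the supersingular locus has dimension at most $(d-1)/2$. Minimal and maximal curves are supersingular, so their number is $O(q^{(d-1)/2})$ for fixed $g$ and $p$. Hence the $r$-th Fourier coefficient is $O(p^{-\abs r/2})$, and the density is real analytic.
\end{proof}

\section{Hodge Euler characteristics}\label{hodge}
For large $g$ the positivity of $c_g^\pm$ already follows from the sum over trees. The following argument works in every genus.

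\begin{proposition}\label{positive}
For $g\geq3$ we have $c_g^+>0$ and $c_g^->0$.
\end{proposition}

\begin{proof}
Fix $\eps$ and let $P$ be the pull-back of $K^\eps[-d]$ to $A$. We know that $c_g^\eps\geq0$. The Euler characteristic of $H^\bullet_c(A,P\otimes\VV_\lambda)$ is a fixed non-zero multiple of $c_g^\eps\dim V_\lambda$, whatever the sign of $\lambda$. If $c_g^\eps$ were zero, then by Corollary~\ref{perv} all groups $H^k_c(A,P\otimes\VV_\lambda)$ would be negligible. These groups carry mixed Hodge structures by \cite{Saito}. So it suffices to show that $\sum_s\abs{e_s(\lambda)}$ is not negligible, where
$$e_s(\lambda):=\sum_k(-1)^k\dim\gr_F^sH^k_c(A,P\otimes\VV_\lambda).$$

Stratify the support of $P$. In the Grothendieck group of mixed Hodge modules, $P$ is an alternating sum of extensions by zero of polarizable variations of Hodge structure $\WW$ on smooth strata $S$. We may assume that there is exactly one term with $\dim S=d$. For this term $\WW$ has rank one and type $(0,0)$. All other strata have smaller dimension.

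For each term choose a compactification $\overline S$ by a normal crossing divisor $D$. The local monodromy of $\VV$ along $D$ is unipotent. The compactly supported cohomology of $\WW\otimes\VV_\lambda$, with its Hodge filtration, is computed by the logarithmic de Rham complex
$$\Omega^\bullet_{\overline S}(\log D)\otimes\overline{\mathcal W}\otimes\overline{\mathcal V}_\lambda;$$
see \cite[\S3]{Saito}. Here $\overline{\mathcal V}_\lambda$ is the canonical extension, and $\overline{\mathcal W}$ is Deligne's extension whose residues have eigenvalues in $(0,1]$.

Let $E$ be the Hodge bundle on $\overline S$, with Chern roots $\xi_1,\dots,\xi_g$, and let $E_\lambda$ be the Schur functor of $E^\vee$ associated with $\lambda$. The representation $V_\lambda$ is a quotient of a generalized Verma module for the Siegel parabolic, and the kernel begins in degree $\lambda_g+1$. Hence
$$\gr^b_F\overline{\mathcal V}_\lambda\cong E_\lambda\otimes\Sym^b(\Sym^2E)\qquad\text{for }0\leq b\leq\lambda_g.$$
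By Hirzebruch--Riemann--Roch there is a constant $s_0$ such that, for $s\leq\lambda_g-s_0$, the number $e_s(\lambda)$ is the coefficient of $y^s$ in
\begin{equation}\label{hrr}
\sum_{(S,\WW)}\pm\int_{\overline S}\gamma_{S,\WW}(y)\,\ch(E_\lambda)\prod_{a\leq b}\frac1{1-ye^{\xi_a+\xi_b}}.
\end{equation}
Here $\gamma_{S,\WW}(y)$ is a Laurent polynomial with coefficients in the cohomology of $\overline S$, independent of $\lambda$. For the term of dimension $d$, its component of cohomological degree zero is $(1-y)^d$.

By Weyl's formula, $\ch_k(E_\lambda)$ is a polynomial in $\lambda$ of degree at most $k+\binom g2$. Put $\delta=d+\binom g2$ and $\kappa=\binom{g+1}2-d=\binom{g-2}2$, so that $\delta+\kappa=g^2$. The part of \eqref{hrr} of degree $\delta$ in $\lambda$ comes only from the stratum of dimension $d$. It equals
$$Q(\lambda)\,(1-y)^{-\kappa},$$
where $Q$ is the part of degree $\delta$ of $\int_{\overline S}\ch_d(E_\lambda)$.

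We claim that $Q\neq0$. Replace $\lambda$ by $\lambda+(m,\dots,m)$ in this integral. The coefficient of $m^d$ is $\pm\operatorname{rk}(E_\lambda)\int_{\overline S}c_1(E)^d/d!$. The rank of $E_\lambda$ has degree $\binom g2$ in $\lambda$. The integral of $c_1(E)^d$ is positive, since $\det E$ is ample on the Satake compactification. This proves the claim.

If $g=3$, then $\kappa=0$ and $e_0(\lambda)$ is a polynomial of degree $g^2$ for $\lambda_g\geq s_0$, so we are done. Let $g\geq4$. As a function of $y\in\C^*$, the expression \eqref{hrr} is rational with its only pole at $y=1$. After enlarging $s_0$, it follows that for $s_0\leq s\leq\lambda_g-s_0$ the number $e_s(\lambda)$ is a polynomial in $(s,\lambda)$. Its part of degree $\delta$ in $\lambda$ is $Q(\lambda)\binom{s+\kappa-1}{\kappa-1}$, so its total degree is at least $g^2-1$. Choose a partition $\nu$ with $\nu_g>0$ such that the top homogeneous part of this polynomial does not vanish identically at $\lambda=\nu$. Comparing the sum with an integral, we see that $\sum_s\abs{e_s(n\nu)}$ is at least a positive multiple of $n^{g^2}$ for large $n$.
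\end{proof}

\section{From infinite level to large weight}\label{iwasawa}
In this section we prove Theorem~\ref{conc}. Let $g\geq1$ and $N=g^2$. Let $\mathfrak g$ be the Lie algebra of $\Sp_{2g}$ over $\Zl$, and let $G=\exp(\ell^2\mathfrak g)$ be the principal congruence subgroup of level $\ell^2$ in $\Sp_{2g}(\Zl)$. The Iwasawa algebra $\Lambda=\Zl[[G]]$ is a local Noetherian domain \cite{DDMS}, so it has a skew field of fractions.

\subsection{The action of the Iwasawa algebra}
Let $\widehat U$ be the $\ell$-adic completion of the enveloping algebra of $\ell\mathfrak g$. The exponential series defines a ring homomorphism $\Lambda\to\widehat U$, compatible with the actions on every $V_\lambda$. An \emph{affinoid Verma module} is a $\widehat U[1/\ell]$-module induced from a $\Zl$-valued character of $\ell\mathfrak b$, where $\mathfrak b\subset\mathfrak g$ is a Borel subalgebra. Every odd prime is very good for $\Sp_{2g}$, so the following result applies.

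\begin{theorem}[Ardakov--Wadsley \cite{AW}]\label{aw}
The algebra $\Lambda$ acts faithfully on every affinoid Verma module.
\end{theorem}

\begin{proposition}\label{kernel}
For every non-zero $f\in\Lambda$, the kernel of $f$ on $V_\lambda$ is negligible.
\end{proposition}

\begin{proof}
Let $x_1,\dots,x_N$ be root coordinates on the big cell of the flag variety over $\Zl$. By the Borel--Weil theorem, $V_\lambda$ is a space of polynomials in $x$. Comparing torus weights shows that their degrees are at most $n:=c\abs\lambda$, for an integer $c$ depending only on $g$. An element $X\in\mathfrak g$ acts by a first order differential operator $\phi_\lambda(X)$. Its coefficients lie in $\Zl[x]$ and are affine linear in $\lambda$. The same formulas define an action on $\Zl[x]$ for every $\lambda\in\Zl^g$.

Put $y_k=\ell\,\partial/\partial x_k$. Let $\widehat D$ be the $\ell$-adic completion of the ring generated over $\Zl$ by the $x_k$ and $y_k$. Then $\widehat D/\ell\widehat D=\Fi_\ell[x,y]$, and $\phi_\lambda$ extends to a homomorphism $\widehat U\to\widehat D$.

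We first show that $\phi_\lambda(f)\neq0$ for all $\lambda\in\Zl^g$. Consider the module $\widehat D/\sum_k\widehat Dx_k$. Its generator is an eigenvector for $\ell\mathfrak b$, where $\mathfrak b$ is the stabilizer of the origin. Its reduction modulo $\ell$ is $\Fi_\ell[y]$. If $X$ runs through a basis of the nilpotent subalgebra opposite to $\mathfrak b$, the elements $\ell X$ act on this reduction as multiplication by a basis of the linear forms. So after inverting $\ell$ the module is an affinoid Verma module, and Theorem~\ref{aw} applies.

Write $\phi_\lambda(f)=\ell^eu_\lambda$, where $u_\lambda\in\widehat D$ has non-zero reduction $\bar u_\lambda\in\Fi_\ell[x,y]$. The element $\phi_\lambda(f)$ depends continuously on $\lambda$, so $\bar u_\lambda$ is locally constant. Since $\Zl^g$ is compact, the degrees of the $\bar u_\lambda$ are bounded by a constant $m$.

Now let $\lambda$ be a partition. Choose a finite unramified extension $\mathcal O$ of $\Zl$, with residue field $\Fi$, and a point $a\in\mathcal O^N$ such that $p(y):=\bar u_\lambda(a,y)\in\Fi[y]$ is non-zero. Let $L$ be the $\mathcal O$-span of the polynomials
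$$e_b=\frac{(x-a)^b}{\ell^{\abs b}\,b!},\qquad b\in\Z_{\geq0}^N.$$
If $1_k$ denotes the $k$-th unit vector, then
$$y_ke_b=e_{b-1_k},\qquad(x_k-a_k)e_b=\ell(b_k+1)\,e_{b+1_k},$$
where $e_{b-1_k}=0$ for $b_k=0$. So $\widehat D$ acts on the completion of $L$, and $u_\lambda$ acts on $L/\ell L$ as $p(y)$.

Let $L_n\subset L$ be the span of the $e_b$ with $\abs b\leq n$. Let $W$ be the intersection of $L_n$ with the kernel of $f$ on $V_\lambda\otimes\mathcal O$. This is a saturated submodule of $L_n$, its rank is the dimension of the kernel, and it is killed by $u_\lambda$. Hence $W/\ell W$ lies in the kernel of $p(y)$ on $L_n/\ell L_n$. The latter module is dual to $\Fi[y]/(y)^{n+1}$. For $n\geq m$ we obtain
$$\operatorname{rk}W\leq\dim\Fi[y]/\bigl(p,(y)^{n+1}\bigr)\leq\binom{n+N}N-\binom{n-m+N}N,$$
and the right hand side is $O(n^{N-1})$.
\end{proof}

\begin{corollary}\label{complex}
Let $C_\bullet$ be a complex of free $\Lambda$-modules of finite rank with $H_k(C_\bullet)=0$. Then $H^k(\Hom_\Lambda(C_\bullet,V_\lambda))$ is negligible.
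\end{corollary}

\begin{proof}
Let $\partial$ be a matrix over $\Lambda$ that has rank $r$ over the skew field of fractions. Clearing denominators, we find matrices $\alpha,\alpha'$ over $\Lambda$ with $\alpha\partial\alpha'=f\cdot I_r$ and $f\neq0$. By Proposition~\ref{kernel}, the linear map defined by $\partial$ on copies of $V_\lambda$ has rank at least $r\dim V_\lambda$ minus a negligible amount. Apply this to the two differentials at $C_k$, whose ranks add up to the rank of $C_k$.
\end{proof}

\subsection{The concentration theorem}
For $m\geq2$, let $A_m\to A$ be the cover of level $\ell^m$. The Galois group of this tower is $G$. Let $A_m^*$ be the Satake compactification of $A_m$.

\begin{theorem}[\cite{Scholze}, \cite{Reinecke}; see also \cite{HJ}]\label{perfd}
Let $\mathcal F$ be a constructible $\Fi_\ell$-sheaf on $A_2^*$. Then $\varinjlim_mH^k(A_m^*,\mathcal F)=0$ for $k>\dim\operatorname{supp}\mathcal F$.
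\end{theorem}

Scholze proves that the tower $A_m^*$ is perfectoid and deduces the case of the constant sheaf on $A$, extended by zero. By d\'evissage, the general case reduces to the constant sheaf on a variety that is finite over $A_2^*$. The induced tower has a perfectoidization by \cite[Theorem~10.11]{BS}, and the same deduction applies to it.

\begin{proof}[Proof of Theorem~\ref{conc}]
(i) The sheaf $\mathcal H^{-e}P$ has support of dimension at most $e$. So it suffices to show that $H^k_c(Y,\WW\otimes\VV_\lambda)$ is negligible for $k>\dim Y$, where $Y\subset A$ is locally closed and $\WW$ is a local system of free $\Zl$-modules of finite rank on $Y$.

Triangulate a compactification of $Y$ so that the boundary is a subcomplex. The simplices in $Y$ give a bounded complex $C_\bullet$ of free $\Lambda$-modules of finite rank such that $\Hom_\Lambda(C_\bullet,M)$ computes $H^\bullet_c(Y,\WW\otimes M)$ for every $\Lambda$-module $M$. Take for $M$ the space of locally constant functions $G\to\Fi_\ell$. We find that the Pontryagin dual of $H_k(C_\bullet/\ell)$ is
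$$\varinjlim_mH^k_c(Y\times_AA_m,\WW/\ell).$$
This vanishes for $k>\dim Y$, by Theorem~\ref{perfd} applied to the extension by zero of $\WW/\ell$. By Nakayama's lemma, $H_k(C_\bullet)=0$ in the same range. Now apply Corollary~\ref{complex}.

(ii) The assertion says that the cone of $R\Gamma_c(A,P\otimes\VV_\lambda)\to R\Gamma(A,P\otimes\VV_\lambda)$ has negligible cohomology. This property is stable under shifts, cones and summands. So we may take $P=Rf_*\Ql$, with $f:Y\to A$ projective and $Y$ smooth.

Let $u:Y\to\overline Y$ be a compactification by a simple normal crossing divisor $D$. The cone is $R\Gamma(D,Ru_*\VV_\lambda|_D)$. The monodromy $\gamma\in G$ around a component of $D$ is not the identity. Otherwise the abelian scheme would have good reduction at the generic point of that component, and this would contradict the properness of $f$.

At a point on $e$ components of $D$, the stalk of $Ru_*\VV_\lambda$ is the Koszul complex of the commuting operators $\gamma_1-1,\dots,\gamma_e-1$ on $V_\lambda$. Its cohomology has dimension at most $2^e\dim\ker(\gamma_1-1)$, which is negligible by Proposition~\ref{kernel}. The cohomology sheaves are locally constant along a finite stratification of $D$ that does not depend on $\lambda$. Hence their cohomology on $D$ is negligible as well.
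\end{proof}

\end{document}
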